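# The variety of Jordan algebras has infinite basic rank and infinite basic superrank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic ≠ 2, no finitely generated algebra generates the variety of all Jordan algebras. This settles Shirshov's basic rank problem for Jordan algebras. In characteristic 0 we prove more: the variety is not generated by the Grassmann envelope of any finitely generated superalgebra.

## 1. Introduction

For a variety 𝒱, let 𝒱ₙ be the subvariety generated by its free algebra of rank n. The *basic rank* of 𝒱 is the least n with 𝒱ₙ = 𝒱, and is infinite if there is none. The variety has *finite basic superrank* if it is generated by the Grassmann envelope G(A) of a finitely generated superalgebra A.

### Previous results

We follow the account of Kuz'min and Shestakov [KS].

- Associative algebras have basic rank 2 (Mal'cev). So do Lie algebras and the variety generated by special Jordan algebras (Shirshov).
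- In 1958 Shirshov asked for the basic ranks of other varieties of nearly associative algebras [Dn, 1.159]. The rank is infinite for alternative and Malcev algebras (Shestakov [Sh]) and for (−1,1)-algebras (Pchelintsev).
- For Jordan algebras, Jord₁ ⊊ Jord₂ ⊊ Jord₃ is classical. In [KS] the basic rank of Jord is recorded as unknown.
- In characteristic 0, every variety of associative algebras has finite basic superrank (Kemer). So does the variety of metabelian Jordan algebras [KS]. The first varieties of infinite basic superrank are due to Zaicev.

### New results

**Theorem A.** *Over every field of characteristic ≠ 2, Jordₙ ≠ Jord for all n.*

**Theorem B.** *Let A be a finitely generated Jordan superalgebra over a field of characteristic 0. Then G(A) satisfies an identity that fails in some Jordan algebra. Thus Jord has infinite basic superrank.*

Both theorems are witnessed by one explicit family of finite-dimensional algebras, constructed in §5.

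Medvedev [M2] studied the radicals of finitely generated free Jordan algebras. Medvedev and Zelmanov [MZ] showed that the Kac superalgebra K₁₀ violates an identity of special algebras. It may be possible to extract the characteristic 0 case of Theorem A from these papers, although I have not seen it stated. A witness such as G(K₁₀) cannot give Theorem B.

### Method and credits

Pchelintsev and Shestakov [PS] compare varieties through Grassmann envelopes. They realize a relatively free superalgebra as a finite module over a commutative coefficient ring, and they express the absence of a model algebra from a variety by a nilpotency identity. The argument in §7 resembles this scheme, with superalgebras of bilinear forms in place of superalgebras of vector type.

To treat all Jordan algebras we need annihilators of s-identities (§4). The ideas of counting eigenvalues and of "eating" associative words are Zelmanov's ([Z]; see also [SZ]). Theorem 4.1 is a tool for which I claim no priority, and it is proved in full.

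Besides textbook material [J], we use three published theorems. A Jordan algebra is *PI* if it satisfies an identity that fails in some special Jordan algebra.

- **(M)** The universal multiplicative envelope of a finitely generated Jordan PI-algebra is an associative PI-algebra (Medvedev [M1]).
- **(VZ)** In characteristic 0, a finitely generated Jordan PI-algebra has the same identities as some finite-dimensional Jordan algebra (Vais and Zelmanov [VZ]).
- **(V)** In characteristic 0, the identities of the Jordan algebra of a nondegenerate symmetric bilinear form on an infinite-dimensional space have a finite basis (Vasilovsky [V]).

Theorem A uses only (M). Theorem B uses only (VZ) and (V).

## 2. Notation

An identity of a scalar extension splits into identities over the original field. We may therefore assume that the field k is algebraically closed, of characteristic ≠ 2. We adjoin units unless stated otherwise.

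Let FJ[X] be the free unital Jordan algebra, and put Fₙ = FJ[x₁,…,xₙ]. In associative algebras write a∘b = (ab+ba)/2. Let S be the kernel of the natural map π: FJ[X] → k⟨X⟩. Its elements are the *s-identities*. Put Sₙ = S ∩ Fₙ.

We write $aR_b=ab$, $U_{a,b}=R_aR_b+R_bR_a-R_{ab}$ and $U_a=U_{a,a}$. The operators $[R_a,R_b]$ are derivations, and

$$[R_{ab},R_c]+[R_{bc},R_a]+[R_{ca},R_b]=0,\tag{1}$$

$$R_aR_bR_c+R_cR_bR_a+R_{(ac)b}=R_aR_{bc}+R_bR_{ca}+R_cR_{ab}.\tag{2}$$

By (2), the multiplication algebra of Fₙ is generated by the $U_{x_i,x_j}$ with 0 ≤ i,j ≤ n, where x₀ = 1. Also by (2), for every polynomial ψ,

$$2R_{\psi(x)}=\psi(\lambda)+\psi(\mu),\qquad\text{where }\lambda+\mu=2R_x,\quad \lambda\mu=U_x.\tag{3}$$

For a polynomial f, let f(J) be the ideal generated by its values in J. Put $\hat f=(fa)b$, with new variables a and b. Then **the values of $\hat f$ span f(J)**. Indeed, the span V of the values of f is stable under derivations. Hence, for v ∈ V, the element $vR_aR_bR_c$ is symmetric in a,b,c modulo (VJ)J. By (2) it lies in (VJ)J.

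For an idempotent e, write the Peirce decomposition as J = J₁ ⊕ N ⊕ J₀. Subscripts on elements denote components. We use the following standard relations.

- **(P1)** J₁J₀ = 0 and N² ⊆ J₁+J₀. The maps $\rho_i(a)=2R_a|_N$ are unital Jordan homomorphisms Jᵢ → End N with commuting images.
- **(P2)** For a ∈ Jᵢ and n,n′ ∈ N, we have $(nn')_i\,a=((na)n')_i+(n(n'a))_i$ and $((na)n')_{1-i}=(n(n'a))_{1-i}$.
- **(P3)** $(n^2)_1n=(n^2)_0n$ for n ∈ N.

## 3. Peirce decomposition in the free algebra

Fix a variable x and a finite set Y of other variables. Let M(Y) ⊂ FJ[x,Y] and M′(Y) ⊂ k⟨x,Y⟩ consist of the elements that are multilinear in Y. Both are modules over the polynomial ring

$$\Lambda(Y)=k[\sigma_y,\tau_y: y\in Y],$$

where $\sigma_y$ substitutes $2yR_x$ for y, and $\tau_y$ substitutes $yU_x$ for y. The map π is Λ(Y)-linear.

A *point* p of Spec Λ(Y), always taken closed, assigns to each y the two roots of $t^2-\sigma_y(p)t+\tau_y(p)$. We call them the *ends* of y. The map from ordered ends to points is finite, so it takes closed sets to closed sets.

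An element x of a finite-dimensional Jordan algebra has spectral idempotents $e_\alpha\in k[x]$, with $e_\alpha=0$ if α is not an eigenvalue. The Peirce space $J_{\alpha\beta}$ is the joint generalized eigenspace of $(2R_x,U_x)$ for (α+β, αβ).

A *realization* of p is an evaluation of x and Y in a finite-dimensional Jordan algebra such that each y with ends α,β lies in $J_{\alpha\beta}$. An *associative realization* is such an evaluation by symmetric elements of a finite-dimensional associative algebra with involution.

**Lemma 3.1.**

(a) *M(Y) and M′(Y) are finitely generated Λ(Y)-modules.*

(b) *Let M₀ ⊆ M(Y) be a submodule and let w ∈ M(Y). Suppose that in every realization of p the value of w is the value of some element of M₀. Then qw ∈ M₀ for some q with q(p) ≠ 0. The same holds for M′(Y) and associative realizations.*

*Proof.* (a) Put m = |Y|. Each ordering y₁,…,yₘ of Y contributes a summand k[λ₀,…,λₘ] to M′(Y), where λᵢ records the power of x in the i-th gap. On this summand $\sigma_{y_i}=\lambda_{i-1}+\lambda_i$ and $\tau_{y_i}=\lambda_{i-1}\lambda_i$. Each λᵢ is therefore integral over Λ(Y), which settles M′(Y).

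For M(Y) we use the graded Nakayama lemma. It suffices to bound the x-degree of nonzero multilinear monomials in $FJ[x,Y]/(yR_x,\,yU_x: y\in Y)$.

Say that a has *level d* if axⁿ = 0 for all n ≥ d. By (3), each y has level 1. Multiplication by a power of x preserves level d. If a has level d, then (1) gives $[R_{x^n},R_a]=0$ for n ≥ 2d. So a product of two elements of level d has level 2d. Thus every submonomial involving Y has level d = 2ᵐ.

The polynomials λⁿ+μⁿ with n ≥ d have no common zero except the origin. Hence the ideal they generate in k[λ+μ, λμ] contains all homogeneous elements of degree at least some c. A multilinear monomial is a binary tree with m leaves, with a product of operators $R_{x^i}$ applied at each of its 2m−1 nodes. It vanishes if its x-degree is at least (2m−1)c.

(b) Let 𝔪 be the maximal ideal of p, and fix l ≥ 1. Factor FJ[x,Y] by all monomials of degree ≥ 2 in some y, and by the elements

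$$y(2R_x-\sigma_y(p))^l,\qquad y(U_x-\tau_y(p))^l\qquad(y\in Y).$$

The quotient is k[x] ⊕ Q, where Q is the ideal generated by Y. The kernel of M(Y) → Q lies in 𝔪ˡM(Y). By (a), applied to the subsets of Y, the ideal Q is finite-dimensional.

So Q is annihilated by an ideal 𝔠 of finite codimension in k[λ+μ, λμ]. Choose a nonconstant polynomial φ with φ(λ), φ(μ) ∈ 𝔠k[λ,μ]. The ring k[λ,μ] is free over its symmetric subring, so (3) shows that φ(x)k[x] annihilates Q. Factoring out this ideal leaves Q unchanged and gives a realization of p.

Therefore w ∈ M₀ + 𝔪ˡM(Y) for every l. Krull's intersection theorem gives q. In the associative case use the same relations, and choose φ(x) annihilating Q on both sides. The resulting ideal is stable under reversal, and the argument is the same. ∎

**Lemma 3.2.** *Let J = J₁ ⊕ N ⊕ J₀. Let f ∈ S be linear in each of one or two distinguished variables. Then f vanishes when these variables take values in N and all the others take values in J₁+J₀.*

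*Proof.* Let Cᵢ be the unital special universal envelope of Jᵢ. Put C = C₁×C₀, with the natural map ι: J₁+J₀ → C. By (P1), N is a C₁–C₀-bimodule N⁺, and also a C₀–C₁-bimodule N⁻. In both, ι(a) acts as $2R_a$.

Take second copies N′⁺ and N′⁻, and form the tensor algebra over C of N⁺ ⊕ N⁻ ⊕ N′⁺ ⊕ N′⁻. Primed elements will be taken in the second copies. Put ⟨n⟩ = n⁺+n⁻. Then ⟨n⟩∘ι(a) = ⟨na⟩ for a ∈ J₁+J₀. Since f vanishes in this associative algebra, the case of one variable follows.

For two variables, put

$$\xi_1(n,n')=\tfrac12(n^+n'^-+n'^+n^-),\qquad \xi_0(n,n')=\tfrac12(n^-n'^++n'^-n^+).$$

Then ⟨n⟩∘⟨n′⟩ = ξ₁+ξ₀. For a ∈ Jᵢ we have

$$\xi_i(n,n')\circ\iota(a)=\xi_i(na,n')+\xi_i(n,n'a),\qquad \xi_{1-i}(n,n')\circ\iota(a)=0.$$

Define a linear map θ to J by θ(n⁺n′⁻) = 2(nn′)₁ and θ(n⁻n′⁺) = 2(nn′)₀, and by zero on the other summands. It is well defined by the second formula of (P2). We have θ(ξᵢ) = (nn′)ᵢ. The first formula of (P2) gives θ(ξ∘ι(a)) = θ(ξ)a on the span of the ξᵢ.

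Every monomial of f has the form ((zW)(z′W′))W″, where z,z′ are the distinguished variables and W,W′,W″ involve only the others. So θ takes the value of f in the tensor algebra, which is zero, to its value in J. ∎

Let H(Y) ⊂ M′(Y) consist of the elements fixed by the reversal ∗, and write {w} = w+w∗. Call a point *thin* if some scalar occurs exactly once or exactly twice among its 2|Y| ends.

**Proposition 3.3.** *Let |Y| ≥ 2. The map π: M(Y) → H(Y) becomes an isomorphism after localization at any thin point.*

*Proof.* We apply Lemma 3.1(b). In a realization, let e be the spectral idempotent of the scalar in question. If both occurrences of the scalar belong to one variable, then that variable lies in J₁ and the others lie in J₀. All multilinear monomials then vanish.

Otherwise one or two variables z,z′ lie in N, the rest of Y lies in J₀, and x ∈ J₁+J₀. Lemma 3.2 shows that ker π evaluates to zero. This proves injectivity.

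For surjectivity, work in an associative realization and put z⁺ = ez(1−e). Consider elements u = cz⁺d, where c ∈ ek[x] and d is a word in (1−e)x and the undistinguished variables. The element {u} is obtained from z by successive Jordan multiplications by 2c and by twice the letters of d. With one distinguished variable, every symmetrized word {w} is a sum of such elements {u}.

With two distinguished variables, {w} is a sum of elements $\{uu'^*\}$ and $\{u^*u'\}$, where u′ is built in the same way from z′. These are the images of 2{u}∘{u′} under $U_e$ and $U_{1-e}$. Since e ∈ k[x], all these expressions are values of elements of π(M(Y)). ∎

## 4. Annihilators of s-identities

**Theorem 4.1.**

(a) *For every multilinear f ∈ S there is g ∉ S such that f(J)g(J) = 0 in every Jordan algebra J.*

(b) *For every n there is g ∉ S such that Sₙ·g(Fₙ) = 0.*

Part (b) needs a lemma. Call a multilinear map Φ on Jʳ *balanced* if, for every pair of adjacent positions,

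$$\Phi(\dots,a,b,\dots)+\Phi(\dots,b,a,\dots)=2\Phi(\dots,ab,1,\dots).\tag{4}$$

Taking b = 1 shows that an entry 1 can be moved freely.

**Lemma 4.2.** *For every n there is r such that every balanced map on Fₙʳ satisfies Φ(s,1,…,1) = 0 for all s ∈ Sₙ.*

*Proof.* Let Eᵣ(J) be the quotient of $J^{\otimes r}$ by the relations (4). Write [a₁,…,aⱼ] for the class of a tensor padded with 1's. Reversal and concatenation are well defined. The direct limit of the Eᵣ(FJ[X]) is an associative algebra generated by X and mapping onto k⟨X⟩, so it equals k⟨X⟩.

*Step 1.* In k⟨a,x₁,…,xₙ⟩, let Lⱼ be the span of the products bw, where b is a Jordan polynomial linear in a and w is a word of length ≤ j in the xᵢ. We claim that Lₙ₊₁ = Lₙ.

We have [b,xᵢ] = 2bxᵢ − 2b∘xᵢ and

$$[b,c\circ c']=[b\circ c,c']+[b\circ c',c].$$

By induction, bc ∈ L₁ for every Jordan polynomial c in the xᵢ.

It follows that bc₁⋯cⱼ ∈ Lⱼ for such polynomials c₁,…,cⱼ. To see this, rewrite bc₁ as an element of L₁, move the resulting letter to the right using xᵢc = −cxᵢ+2xᵢ∘c, and use induction on j. Hence $bx_{i_1}\cdots x_{i_j}$ is alternating in its letters modulo Lⱼ₋₁. This proves the claim.

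*Step 2.* Let w and w′ range over the words of length ≤ n. Step 1 gives finitely many equalities

$$awx_i=\sum_{w'}\varphi_{w,i,w'}(a)\,w',$$

with Jordan polynomials φ linear in a. They all hold in $E_t(FJ[a,x_1,\dots,x_n])$ for some t ≥ n+2. So they hold in $E_t(F_n)$ for every a ∈ Fₙ, with the same t.

The same formulas define operators xᵢ on $V=\bigoplus_w F_n\otimes w$. They make V a right module over the free algebra k⟨x₁,…,xₙ⟩. Send a⊗w to [a,w]. Then [v,xᵢ] = [vxᵢ] in $E_t(F_n)$ for all v ∈ V.

*Step 3.* Put r = 2t+1 and $\beta(v,b,v')=[v,b,v'^*]\in E_r(F_n)$. For 0 ≤ i,j ≤ n, Step 2 and (4) give

$$\beta(vx_j,1,v')=\beta(v,1,v'x_j),$$

$$2\beta(v,bU_{x_i,x_j},v')=\beta(vx_i,b,v'x_j)+\beta(vx_j,b,v'x_i).$$

Consider the elements b such that β(v,b,v′) = β(vπ(b),1,v′) for all v,v′. They form a subspace that contains 1 and is stable under every $U_{x_i,x_j}$. This subspace is therefore Fₙ. Taking b = s ∈ Sₙ and v = v′ = 1⊗1 gives [s] = 0. ∎

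*Proof of Theorem 4.1.* Given l, put ν = 2l+1 and Z = {z₁,…,z_ν}. The points at which some scalar occurs at least three times among the ends of Z form a closed set. Choose Δ ∈ Λ(Z) that vanishes on this set but not at a point where zᵢ has ends γᵢ₋₁,γᵢ, with all γᵢ distinct.

Put $h=z_1R_{z_2}\cdots R_{z_\nu}$. Then Δᶜh ∉ S for every c. Indeed, the component of π(Δᶜh) for the ordering z₁,…,z_ν is a polynomial in the λᵢ that is nonzero at λᵢ = γᵢ.

Suppose Y consists of Z and at most l other variables. If Δ(p) ≠ 0, then the ends of Z take at least 2l+1 distinct values, each at most twice. One of these values is not an end of any other variable, so p is thin. By Proposition 3.3 and the Nullstellensatz,

$$\text{a power of }\Delta\text{ annihilates the kernel and cokernel of }\pi:M(Y)\to H(Y).\tag{5}$$

(a) Take l = deg f+4. The product $\hat f\hat h$, in disjoint variables, lies in ker π. By (5), $\hat f\hat g=0$ for some g = Δᶜh.

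(b) Take r from Lemma 4.2 and put l = r+2. By (5) there is a Jordan polynomial Φ(a₁,…,aᵣ), depending also on x and the variables of $\hat h$, such that

$$\pi(\Phi)=\Delta^c\{\pi(\hat h)a_1\cdots a_r\}.$$

The differences between the two sides of (4) lie in ker π. So does $\Phi(a_1,1,\dots,1)-2(\Delta^c\hat h)a_1$. The operator Δ commutes with substitutions in the aᵢ. So after multiplying Φ by a further power of Δ, and increasing c accordingly, all these differences vanish.

Put g = Δᶜh. For any values of its other variables in Fₙ, the map Φ is now balanced, and $\Phi(s,1,\dots,1)=2\hat g s$. Lemma 4.2 completes the proof. ∎

## 5. The algebras J⁽ᵐ⁾ and the proof of Theorem A

Let m ≥ 2, and let V have an orthonormal basis v₁,…,v₂ₘ. Let Bₘ = ke ⊕ V be the Jordan algebra of the form, with unit e. The Clifford algebra C of V equals End Σ, where dim Σ = 2ᵐ. Let ω be a multiple of v₁⋯v₂ₘ with ω² = 1. It anticommutes with V.

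Let N₁ be the dual of Σ, on which Bₘ acts by transposes. Let N₂, N₃ and W be copies of Σ. Put N = N₁⊕N₂⊕N₃ and Q = Sym²N. In C⊗C put

$$\Omega=\sum_i\omega v_i\otimes\omega v_i,\qquad K_1=\Omega-\omega\otimes\omega,\quad K_2=-\Omega-\omega\otimes\omega,\quad K_3=2\,\omega\otimes\omega.$$

Define a commutative graded algebra Bₘ ⊕ N ⊕ Q ⊕ W, with summands of degrees 0, 1, 2, 3, as follows.

- An element of Bₘ multiplies N and W by half its Clifford action.
- The product N×N → Q is the canonical one, and (nn′)a = (na)n′+n(n′a) for a ∈ Bₘ.
- For nᵢ ∈ Nᵢ and {i,j,l} = {1,2,3}, put $(n_in_j)n_l=(n_1\otimes\mathrm{id})\big(K_l(n_2\otimes n_3)\big)\in W$.
- A triple product with two factors in the same Nᵢ is zero. All products of degree ≥ 4 are zero.

Let J⁽ᵐ⁾ be the unital hull of this algebra.

**Lemma 5.1.** *J⁽ᵐ⁾ is a Jordan algebra, W is a minimal ideal, and J⁽ᵐ⁾/W is special.*

*Proof.* We first show that, for n ∈ N, q ∈ Q and a ∈ Bₘ,

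$$n^2n=0,\qquad (qa)n=(qn)a+q(na).\tag{6}$$

The first relation follows from K₁+K₂+K₃ = 0. The second is clear for a = e. For a = v ∈ V, put v′ = v⊗1 and v″ = 1⊗v. The second relation then amounts to

$$v'K_3+K_3v'=v''K_3+K_3v'',\qquad [v'-v'',K_2]=0,\qquad [v'+v'',K_1]=0.$$

Both sides of the first equation are zero. The other two follow from

$$[v',\omega\otimes\omega]=[v'',\Omega]=-2\,\omega v\otimes\omega,\qquad [v',\Omega]=[v'',\omega\otimes\omega]=-2\,\omega\otimes\omega v.$$

Next, Bₘ⊕N⊕Q, regarded as the quotient by W, embeds in End(N⊕k⊕N∗). An element of Bₘ acts by its Clifford action on N, by zero on k, and by the transpose on N∗. An element n acts by the natural maps N∗ → k → N. The element nn′ acts as (n⊗n′+n′⊗n)/2 ∈ Hom(N∗,N). Hence J⁽ᵐ⁾/W is special, and the components of the Jordan identity of degree ≤ 2 hold.

By (6), the map 2R is a Jordan homomorphism Bₘ⊕Q → End(N⊕W). The corresponding split null extension is therefore Jordan. This verifies the components of degree 3 with one argument in W, or with one argument in Q and one in N.

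It remains to treat three arguments in N and one in Bₘ. The two such components of (z²y)z − z²(yz) are

$$(n^2a)n-n^2(na)\qquad\text{and}\qquad (n^2n')a+2((na)n')n-n^2(n'a)-2(na)(nn').$$

The first vanishes by (6), so 2((na)n)n = n²(na). Linearizing n²n = 0 gives 2((na)n)n = −n²(na). Hence n²(na) = 0.

By (6) and the relation (nn′)n″+(n′n″)n+(n″n)n′ = 0, the second component equals

$$-4(nn')(na)-2n^2(n'a).$$

This is a linearization of −2n²(na), so it vanishes too. Finally, W is minimal because Σ is an irreducible C-module. ∎

**Lemma 5.2.** *There is an s-identity f₀ that takes a nonzero value in W in every J⁽ᵐ⁾.*

*Proof.* Put $w=t[R_aR_b,R_cR_d]$, and choose distinct scalars α₁,α₂,α₃. Let p be the point at which t has ends α₁,α₂, the variables a,b have ends α₁,α₃, and c,d have ends α₂,α₃.

In an associative realization 𝒜, the operator $R_aR_b$ acts on 𝒜₁₂ by left multiplication by b₁₃a₃₁/4. The operator $R_cR_d$ acts there by right multiplication by c₂₃d₃₂/4. On 𝒜₂₁ the sides are exchanged. So w evaluates to zero. By Lemma 3.1(b), f₀ = qw lies in S for some q with q(p) ≠ 0.

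In J⁽ᵐ⁾ take e₁ = (e+v₁)/2, e₂ = 1−e, e₃ = (e−v₁)/2 and x = α₁e₁+α₂e₂+α₃e₃. Choose s ≠ 0 in Σ with v₁s = s and v₂v₃s = κs, so that κ² = −1. Choose t ∈ N₁ fixed by the Clifford action of v₁, with t(s) = 1. Put

$$a=v_2,\qquad b=v_3,\qquad c=\omega s\in N_2,\qquad d=\omega s\in N_3.$$

These elements lie in the Peirce spaces prescribed by p. The formula for K₃ gives

$$tR_aR_bR_cR_d=\tfrac{\kappa}{2}s,\qquad tR_cR_dR_aR_b=\tfrac12v_3v_2s=-\tfrac{\kappa}{2}s.$$

Since x is a linear combination of the eᵢ, the operator q acts as the scalar q(p). So f₀ takes the value q(p)κs ≠ 0. ∎

**Proof of Theorem A.** Fix n and take g from Theorem 4.1(b). Then Sₙ is a Jordan bimodule over the finitely generated PI-algebra Fₙ/g(Fₙ). By (M), the multiplication operators on Sₙ satisfy a nonzero multilinear associative identity P, say of degree d. Hence Fₙ satisfies all the identities

$$f_0\,P(W_1,\dots,W_d)=0,\tag{7}$$

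where the Wᵢ are arbitrary multiplication operators in new variables.

Take m with 2ᵐ > d. In J⁽ᵐ⁾, extend a nonzero value s₀ of f₀ to a basis s₀,s₁,… of W. Multiplication operators induce all of End W. So we may choose Wᵢ that sends sᵢ₋₁ to sᵢ and kills the other basis vectors. Number the variables so that W₁⋯W_d occurs in P. Then (7) fails, and J⁽ᵐ⁾ ∉ Jordₙ. ∎

## 6. Nilpotency in the presence of a large Bₘ

From now on char k = 0. Let B_∞ be the union of the Bₘ, and let T be its ideal of identities. The Jordan algebra of any symmetric bilinear form over a commutative k-algebra satisfies T, as one sees by specializing a generic form.

**Proposition 6.1.** *Let g ∉ S be multilinear of degree d, and let m ≥ max(d+1,5). Let J = J₁⊕N⊕J₀ be the Peirce decomposition for an idempotent e. Suppose that J₁ satisfies g and contains Bₘ with unit e. Then*

$$NR_{u_1}\cdots R_{u_d}=0\qquad\text{for all }u_i\in T(J)\cap J_1.$$

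*Proof.* In this proof, operators on N act on the left. The map ρ = ρ₁ makes N a C-module. So N = Σ⊗P for some vector space P, and L = ρ(J₁) lies in C⊗End P.

*Step 1: a filtration.* For I ⊆ {1,…,2m}, let $v_I$ be the corresponding Clifford monomial. The space L is stable under conjugation by unit vectors of V. Conjugation by the vᵢ separates the monomials $v_I$. Conjugation by the (vᵢ−vⱼ)/√2 permutes those of equal length, up to sign. Thus

$$L=\bigoplus_I v_I\otimes L_{|I|}$$

for subspaces Lⱼ ⊆ End P. If $v_Kv_I=\varepsilon v_Iv_K$, then

$$2(v_I\otimes a)\circ(v_K\otimes b)=v_Iv_K\otimes(ab+\varepsilon ba).\tag{8}$$

Multiplying by vᵢ⊗1 shows that L₂ⱼ = L₂ⱼ₊₁ for j < m.

Put 𝔞 = L₂+L₄+⋯+L₂ₘ₋₂. Let |I| and |K| be even, with 0 < |I| < 2m. We may choose I different from K and from its complement. Then (8) gives ab+εba ∈ 𝔞. By induction, each 𝔞ʲP is stable under all the Lᵢ. Hence the spaces

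$$N^{[j]}=\Sigma\otimes\mathfrak a^jP$$

are stable under L. They are also stable under ρ₀(J₀), which commutes with L.

*Step 2: $N^{[d]}=0$.* Put $\psi_i^\pm=(v_{2i-1}\pm\sqrt{-1}\,v_{2i})/2$ and $p_i=[\psi_i^+,\psi_i^-]$. The pᵢ commute, and Σ is the sum of their one-dimensional joint eigenspaces $\Sigma_\mu$, for μ ∈ {±1}ᵐ. The operator $\psi_i^\pm$ kills $\Sigma_\mu$ if μᵢ = ±1. Otherwise it maps $\Sigma_\mu$ isomorphically onto the eigenspace with the i-th sign reversed.

Let i ≠ l, and let j be even with 0 < j < 2m. If Π is a product of (j−2)/2 distinct p's with indices other than i and l, then, for all choices of signs,

$$\psi_i^\pm\psi_l^\pm\Pi\otimes L_j\subseteq L.\tag{9}$$

Number the variables so that y₁⋯y_d occurs in π(g). Substitute elements $y_i=\psi_i^+\psi_{i+1}^-\Pi_i\otimes a_i$ of the form (9). Apply the result to $\Sigma_\mu\otimes P$, where the only positive coordinate of μ is the (d+1)-st. Only the word y₁⋯y_d survives. Hence a₁⋯a_d = 0, and so 𝔞ᵈ = 0.

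It now suffices to show that T(J)∩J₁ annihilates each *layer* $N^{[j]}/N^{[j+1]}$. Put 𝔦 = (N²)₁. By (P2), 𝔦 is an ideal of J₁, and 𝔦+N+J₀ is an ideal of J. Therefore T(J)∩J₁ ⊆ T(J₁)+𝔦.

*Step 3: T(J₁) annihilates the layers.* On a layer, L acts through

$$(k1+V)\otimes\bar L_0+\omega\otimes\bar L_{2m}.$$

By (8), [L₀,L₀] ⊆ L₂ and [L₀,L₂ₘ] ⊆ L₂ₘ₋₁ = L₂ₘ₋₂. So $\Gamma=\bar L_0$ is a commutative associative algebra that commutes with $\bar L_{2m}$. The image of L is thus the Jordan algebra of a symmetric bilinear form on the Γ-module $V\otimes\Gamma+\omega\otimes\bar L_{2m}$. It satisfies T.

*Step 4: a rank bound.* Let P′ be a vector space. We claim:

(∗) *An operator in (k1+V+kω)⊗End P′ that kills $\Sigma_\nu\otimes P'$ for all but at most 2m+2 weights ν is zero.*

Each matrix coefficient of such an operator is an element y = λ+v, with v ∈ V+kω, of rank at most 2m+2 < 2ᵐ⁻¹. Suppose y ≠ 0. If λ = 0, choose v′ ∈ V+kω not orthogonal to v. If λ ≠ 0, choose an anisotropic v′ orthogonal to v. In both cases yv′+v′y is invertible. So y has rank at least 2ᵐ⁻¹, a contradiction.

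*Step 5: 𝔦 annihilates the layers.* The ideal 𝔦 is spanned by the elements u = (nn′)₁ with $n\in\Sigma_\mu\otimes P$ and $n'\in\Sigma_{\mu'}\otimes P$. Call a weight ν *good* if it agrees with each of μ and μ′ in at least two coordinates. At most 2m+2 weights are not good. We use induction on the layer.

Consider first $N/N^{[1]}$. A multiple δᵢ of $[R_{v_{2i-1}},R_{v_{2i}}]$ is a derivation of J that acts on N as pᵢ⊗1. It kills e and J₀, and it induces ad pᵢ on L.

Let $n''\in\Sigma_\nu\otimes P$ with ν good. The product nn″ has weight μ+ν for the δᵢ, and this weight has at least two nonzero coordinates. Every weight of k1+V+kω has at most one. Hence (nn″)₀ = 0, and (nn″)₁ annihilates the layer. The same holds for n′n″. The linearization of (P3) now gives

$$\big((nn')_1-(nn')_0\big)n''\in N^{[1]}.$$

By (∗), ρ(u) = ρ₀((nn′)₀) on this layer. So all of ρ(𝔦) commutes with C there. For u ∈ 𝔦, the operator ρ(uv₁) = ρ(u)v₁ then both commutes and anticommutes with v₂. Hence ρ(u) = 0 on the layer.

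Now let j ≥ 1, and assume $\rho(\mathfrak i)N^{[j-1]}\subseteq N^{[j]}$. Take u = (nn′)₁ as above and a good weight ν. Choose i ≠ l with $\nu_i=\mu_i$ and $\nu_l=\mu'_l$. Consider the elements

$$b=\psi_i^{\nu_i}\psi_l^{\nu_l}\Pi\otimes a$$

of the form (9). Each of them kills n and n′. By (P2), any preimage of b in J₁ has zero product with u. So ρ(u)b = −bρ(u), and

$$\rho(u)\,bN^{[j-1]}\subseteq bN^{[j]}\subseteq N^{[j+1]}.$$

The sum of the spaces $bN^{[j-1]}$ contains $\Sigma_\nu\otimes\mathfrak a^jP$. By (∗), u annihilates the j-th layer. ∎

## 7. Proof of Theorem B

The identity f₀ is equivalent to finitely many multilinear s-identities. One of them, f, is nonzero on J⁽ᵐ⁾ for infinitely many m. For these m, Lemma 5.1 gives f(J⁽ᵐ⁾) = W.

We first turn Proposition 6.1 into a nilpotency identity that holds in all Jordan algebras.

**Proposition 7.1.** *There is a Jordan polynomial Ψ(Z; w,u₁,…,u_d), linear in w and in each uᵢ, with the following properties.*

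(a) *In every Jordan algebra J, it vanishes whenever w ∈ f(J) and all uᵢ ∈ T(J).*

(b) *For all large m there are values of Z in J⁽ᵐ⁾ such that Ψ(Z; w,e,…,e) ≠ 0 for every nonzero w ∈ W.*

*Proof.* Take g from Theorem 4.1(a). Passing to a consequence, we may assume that g is multilinear. Let g′ ∉ S be the product of two copies of g in disjoint variables. Put d = deg g′ and m₀ = max(d+1,5).

By the classification of finite-dimensional simple Jordan algebras, those that satisfy g′ and are not algebras of bilinear forms have bounded dimension. Indeed, symmetric matrices of size greater than d violate g′ on the elements $E_{i,i+1}+E_{i+1,i}$. Choose D greater than this bound and greater than 2m₀. Put

$$c_0=\sum_{\sigma}\operatorname{sgn}(\sigma)\,(y_{\sigma(1)}z_1)\cdots(y_{\sigma(D)}z_D),\qquad c=\big(((c_0a)b)b'-(c_0a)(bb')\big)^2,$$

where the long product is left-normed. Let Z be the set of variables of c.

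The polynomial c vanishes on algebras of dimension less than D. It takes scalar values on algebras of bilinear forms. It takes the value e on Bₘ when 2m ≥ D.

Now let Y = {w,u₁,…,u_d}. Call a point *bad* if some uᵢ has an end equal to 0, or if both ends of w occur among the ends of the uᵢ. The bad points form a closed set. Let p be the point at which w has ends 1,0 and every uᵢ has ends 1,1. It is not bad. Choose q ∈ Λ(Y) that vanishes at all bad points, with q(p) ≠ 0. Define

$$\Psi=\big(q^K\cdot wR_{u_1}\cdots R_{u_d}\big)\big|_{x=c(Z)},$$

with K to be chosen. If c = e, all uᵢ = e and w ∈ W, its value is $q(p)^K2^{-d}w$. This proves (b).

For (a), note that f(J) is a bimodule over J/g(J), and that the split null extension satisfies g′. Since Ψ is linear in w, its value may be computed in that extension. By (V), T is generated by finitely many multilinear polynomials tⱼ. So it suffices to show that the finitely many polynomials

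$$\Psi(Z;w,\hat t_{j_1},\dots,\hat t_{j_d}),$$

written in disjoint variables, are consequences of g′.

The number of their variables does not depend on K. Apply (VZ) to the relatively free algebra of that rank in the variety g′ = 0. We obtain one finite-dimensional algebra E, satisfying g′ and possibly without unit, on which it suffices to test these polynomials. Take K = (dim E+1)ᵈ⁺¹.

Evaluate Z in E and put x = c(Z). Work in the unital hull of E. By linearity we may assume that w and the uᵢ ∈ T(E) lie in Peirce spaces for x. This determines a point p′. On the tensor product of these Peirce spaces, q−q(p′) acts nilpotently. So Ψ = 0 if p′ is bad.

Suppose p′ is not bad. Let e be the sum of the spectral idempotents belonging to the ends of the uᵢ. Then uᵢ ∈ J₁ and w ∈ N+J₀. These ends are nonzero, so e ∈ E and J₁ ⊆ E. We may assume e ≠ 0.

By the properties of c, the image of e in E/Rad E is a sum of units of simple components. Each of these components is the algebra of a form of rank at least 2m₀. Embed $B_{m_0}$ diagonally in their sum. The Wedderburn principal theorem lifts it to a subalgebra of J₁ with unit e.

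Proposition 6.1 now gives $wR_{u_1}\cdots R_{u_d}=0$ for all w and uᵢ of this kind. The substitutions making up q preserve the Peirce spaces and the ideal T(E). So Ψ = 0. ∎

Let A be a Jordan superalgebra with homogeneous generators x₁,…,x_l, with a unit adjoined. Let T(A) be the ideal spanned by the values of the superized multilinear elements of T.

**Lemma 7.2.** *There is a multilinear polynomial h that vanishes on G(A/T(A)) and takes the value e on Bₘ for all large m.*

*Proof.* Let Γ be the free supercommutative algebra on symbols tᵢ of parity |xᵢ| and symbols $b_{ij}=(-1)^{|x_i||x_j|}b_{ji}$ of parity |xᵢ|+|xⱼ|. Consider the superalgebra of the generic form,

$$\mathcal D=\Gamma\oplus\Gamma\xi_1\oplus\dots\oplus\Gamma\xi_l,\qquad |\xi_i|=|x_i|,\quad \xi_i\xi_j=b_{ij}.$$

The elements tᵢ+ξᵢ specialize to any elements of the same parities in B_∞⊗G, where G is the Grassmann algebra. A relation between them is therefore a superidentity of B_∞⊗G. Its full linearizations are superizations of elements of T, so it holds in A/T(A). Thus A/T(A) is a quotient of a subalgebra of 𝒟.

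A multilinear polynomial of degree 2n vanishes on G(𝒟) if its superization vanishes on the (l+1)²ⁿ tuples with entries in {1,ξ₁,…,ξ_l}. The values on these tuples have coefficients of degree at most n in the $b_{ij}$. So vanishing on G(𝒟) imposes a number of linear conditions that grows at most exponentially in n.

For large n, some nontrivial linear combination h of the n! monomials

$$(y_{\sigma(1)}z_1)\cdots(y_{\sigma(n)}z_n)$$

therefore vanishes on G(𝒟). Substituting orthonormal vectors of Bₘ isolates any one coefficient of h. After rescaling, h takes the value e. ∎

**Proof of Theorem B.** We first check that in J = G(A), Proposition 7.1(a) holds for all uᵢ ∈ G(T(A)). For each i, choose an even Grassmann monomial γᵢ of large degree in previously unused generators. Then γᵢuᵢ ∈ T(G(A)). By linearity in the uᵢ,

$$\gamma_1\cdots\gamma_d\,\Psi(Z;w,u_1,\dots,u_d)=0.$$

Since the generators in the γᵢ were unused, the factor γ₁⋯γ_d can be cancelled.

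By Lemma 7.2, all values of h on G(A) lie in G(T(A)). Therefore

$$\Psi\big(Z;\ \hat f(Y_0),\ h(Y_1),\dots,h(Y_d)\big)=0,$$

with disjoint sets of variables, is an identity of G(A).

Choose a large m with f(J⁽ᵐ⁾) = W. In J⁽ᵐ⁾ the polynomial $\hat f$ takes a nonzero value in W, and h takes the value e. By Proposition 7.1(b), the identity fails in J⁽ᵐ⁾. ∎
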